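\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newenvironment{stmt}[1]{\par\medskip\noindent\textbf{#1.}\ \itshape}{\par\medskip}
\newcommand{\ot}{\otimes}
\newcommand{\ep}{\varepsilon}
\newcommand{\id}{\mathrm{id}}
\newcommand{\ann}{\operatorname{ann}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\len}{\operatorname{length}}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cO}{\mathcal O}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fc}{\mathfrak c}
\newcommand{\AM}{{}_A\mathcal M}
\newcommand{\AMH}{{}_A\mathcal M^H}
\numberwithin{equation}{section}

\title{The Krull relations for finite-dimensional Hopf algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that every finite-dimensional Hopf algebra $H$ satisfies the six
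Krull relations of Montgomery and Schneider: lying over, incomparability,
going up, and their duals. We also show that a simple module over a faithfully
flat $H$-Galois extension has length at most $\dim H$ over the subalgebra of
coinvariants. No finiteness conditions are imposed on the algebras. Both
results come from an extendibility property of simple objects.
\end{abstract}

\section*{Introduction}

Let $H$ be a Hopf algebra of finite dimension $n$ over a field $k$, and let
$R\subset A$ be a faithfully flat $H$-Galois extension. The main examples are
smash products $A=R\#H$ and, more generally, crossed products. An ideal $\fa$
of $R$ is \emph{$H$-stable} if $\fa A=A\fa$. For a smash product this means that
$\fa$ is stable under the action of $H$. The largest $H$-stable ideal contained
in an ideal $\fc$ of $R$ is denoted by $(\fc:H)$. A prime ideal $P$ of $A$
\emph{lies over} a prime ideal $Q$ of $R$ if $P\cap R=(Q:H)$.

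For crossed products of finite groups, Lorenz and Passman \cite{LP} showed that
the primes of $R$ and $A$ are related much as in a finite extension of
commutative rings. Cohen and Montgomery \cite{CM} did the same for rings graded
by a finite group. Chin studied restricted enveloping algebras \cite{Ch87} and
obtained some of these relations for pointed Hopf algebras \cite{Ch90}.

In 1999 Montgomery and Schneider \cite{MS} formulated six \emph{Krull
relations} for an arbitrary finite-dimensional $H$. Their most complete results
concern semisimple semisolvable Hopf algebras. They left open whether the
relations hold for every $H$, and to our knowledge this problem has remained
open. We solve it by proving

\begin{stmt}{Theorem 6.1}
Let $R\subset A$ be a faithfully flat $H$-Galois extension, $n=\dim H$.
\begin{itemize}
\item[\rm(i)] Over each prime $Q$ of $R$ lie at least one and at most $n$ primes
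of $A$. The $n$th power of their intersection is contained in $(Q:H)A$.
\item[\rm(ii)] Each prime $P$ of $A$ lies over at least one and at most $n$
primes of $R$. The $n$th power of their intersection is contained in $P\cap R$.
\item[\rm(iii)] If an ideal $I$ of $A$ properly contains a prime $P$, then
$I\cap R\ne P\cap R$.
\item[\rm(iv)] If an ideal $\fc$ of $R$ properly contains a prime $Q$, then
$(\fc:H)\ne(Q:H)$.
\item[\rm(v)] If $P$ lies over $Q$, and $Q_1\supset Q$ is a prime of $R$, then
some prime $P_1\supset P$ of $A$ lies over $Q_1$.
\item[\rm(vi)] If $P$ lies over $Q$, and $P_1\supset P$ is a prime of $A$, then
$P_1$ lies over some prime $Q_1\supset Q$ of $R$.
\end{itemize}
\end{stmt}

The bound $n$ cannot be lowered. For $R=k$ and $A=H$ there are $n$ primes when
$H$ is the dual of a group algebra, and the exponent $n$ is needed when
$H=k[x]/(x^p)$ with $x$ primitive and $p=\operatorname{char}k$.

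The closest earlier results for arbitrary $H$ restrict the algebra on which $H$
acts. They include the work of Skryabin and Van Oystaeyen on Noetherian module
algebras \cite{SvO}, and that of Skryabin on orbits of prime ideals \cite{Sk10}
and on Artinian module algebras \cite{Sk11}. Coulembier, Stroi\'nski and
Tubbenhauer \cite{CST} treat algebras of finite length in finite tensor
categories. In these works finiteness is available from the outset. For an
arbitrary algebra it has to be proved, and here we obtain

\begin{stmt}{Theorem 5.3}
Let $R\subset A$ be a faithfully flat $H$-Galois extension, $V$ an $A$-module,
and $M$ an $R$-module.
\begin{itemize}
\item[\rm(i)] $V$ is Noetherian, is Artinian, or has Krull dimension $\alpha$
over $A$ if and only if it has the same property over $R$. The same holds for
the $R$-module $M$ and the $A$-module $A\ot_RM$.
\item[\rm(ii)] $\len_RV\le n\cdot\len_AV$ and
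$\len_A(A\ot_RM)\le n\cdot\len_RM$.
\item[\rm(iii)] The Jacobson radicals satisfy $J(R)^n\subset J(A)$ and
$J(A)^n\subset J(R)A$.
\end{itemize}
\end{stmt}

The method has a parallel in Skryabin's paper on Takeuchi's correspondence
\cite{Sk25}. There flatness over a coideal subalgebra is characterized by an
\emph{extendibility property} of the corresponding factor coalgebra $C$: every
finite-dimensional $C$-comodule embeds in a comodule $U$ over the Hopf algebra
\cite[Th.~4.6]{Sk25}. As a $C$-comodule, $U$ is the tensor product of $U$ and
the simple comodule $k1_C$. So the property says that subquotients of the tensor
multiples of this simple object can be realized as subobjects of such multiples.
Duality then turns an embedding into a map in the opposite direction
\cite[Lemma~7.1]{Sk25}.

We ask the same question about an arbitrary simple module over a comodule
algebra, and find that for finite-dimensional $H$ the answer is always positive.
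This is proved in section~2 by a dimension count. The count is akin to the use
of invariants in long tensor products by Bahturin and Linchenko \cite{BL}.
Section~3 derives the bound $n$ by a Perron--Frobenius argument of the kind
familiar from \cite{EO}. To reach prime ideals, in section~4 we factor out the
objects killed by nonzero costable ideals. This parallels
\cite[section~10]{Sk25}, with bimodules in place of modules. The last two
sections deal with Galois extensions.

\section{Tensoring operations and quotient categories}

Algebras are associative and unital, and $\ot$ means $\ot_k$. Modules are left
modules unless a side is specified. Throughout, $H$ is a Hopf algebra of finite
dimension $n$. Its antipode $S$ is bijective, and there is $t\ne0$ in $H$ with
$ht=\ep(h)t$ for all $h\in H$ \cite[Th.~2.1.3]{Mo}. The letter $U$ always denotes
a finite-dimensional $H$-module. The direct sum of $r$ copies of $V$ is written
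$V^r$.

Let $A$ be a right $H$-comodule algebra with coaction
$\rho(a)=\sum a_{(0)}\ot a_{(1)}$. An ideal $I$ is \emph{costable} if
$\rho(I)\subset I\ot H$. Sums, intersections and products of costable ideals are
costable. The \emph{core}
\[
I_H=\{a\in A\mid\rho(a)\in I\ot H\}
\]
of an ideal $I$ is the largest costable ideal contained in $I$.

For an $A$-module $V$ we make $V\ot U$ an $A$-module by the rule
\begin{equation}
a(v\ot u)=\sum a_{(0)}v\ot a_{(1)}u.
\end{equation}
This operation is exact in both arguments, and
$(V\ot U)\ot U'=V\ot(U\ot U')$. If $H$ acts on $U$ through $\ep$, we call $U$
\emph{trivial}; then $V\ot U\cong V^{\dim U}$. We write $\AM$ for the category
of $A$-modules and $\AMH$ for the category of relative Hopf modules. The next
lemma is well known; for (ii) see \cite[Lemma~3.6]{Sk25}.

\begin{stmt}{Lemma 1.1}
\begin{itemize}
\item[\rm(i)] The $H$-module $U\ot H$ is free of rank $\dim U$. Hence it has a
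trivial submodule of dimension $\dim U$, and
$V\ot U\ot H\cong(V\ot H)^{\dim U}$ naturally in $V\in\AM$.
\item[\rm(ii)] If $X\in\AMH$, then $X\ot U\cong X^{\dim U}$ in $\AM$.
\item[\rm(iii)] If $V\in\AM$ has annihilator $I$, then $V\ot H$ has
annihilator $I_H$.
\end{itemize}
\end{stmt}

\begin{proof}
The map $u\ot h\mapsto\sum h_{(1)}u\ot h_{(2)}$ is $H$-linear from the free
module, on which $H$ acts through the second tensorand, to $U\ot H$. Its inverse
is $u\ot h\mapsto\sum S^{-1}(h_{(1)})u\ot h_{(2)}$. Each copy of $H$ contains the
trivial submodule $kt$. This gives (i).

In (ii) use the map $x\ot u\mapsto\sum x_{(0)}\ot x_{(1)}u$, whose inverse is
$x\ot u\mapsto\sum x_{(0)}\ot S(x_{(1)})u$. Assertion (iii) holds because the
algebra $A/I\ot H$ acts faithfully on $V\ot H$.
\end{proof}

A Serre subcategory $\cS$ of $\AM$ will be called \emph{stable} if
$V\ot U\in\cS$ for all $V\in\cS$ and all $U$. Until the end of section~3 we fix
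such a subcategory and put
\[
\cA=\AM/\cS.
\]
The choice $\cS=0$ gives $\cA=\AM$.

We use the following standard facts \cite[Ch.~III]{Ga}. The category $\cA$ is
abelian, the canonical functor $\AM\to\cA$ is exact, and a module becomes zero in
$\cA$ precisely when it lies in $\cS$. Every subobject of $V$ in $\cA$ comes from
a submodule of $V$. So subquotients, and ascending or descending sequences of
subobjects, are represented by nested submodules. Every isomorphism in $\cA$ is
composed of module maps with kernel and cokernel in $\cS$ and of their inverses.

Since $\cS$ is stable, the functors $?\ot U$ induce exact functors on $\cA$.
Natural transformations between them pass to $\cA$ as well.

\begin{stmt}{Lemma 1.2}
Let $V$ and $Y$ be objects of $\cA$.
\begin{itemize}
\item[\rm(i)] If $Y\ne0$ and $U\ne0$, then $Y\ot U\ne0$.
\item[\rm(ii)] If there is a nonzero morphism $V\to Y\ot H$, then there is a
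nonzero morphism $V\ot H\to Y$.
\end{itemize}
\end{stmt}

\begin{proof}
(i) The object $Y\ot U\ot H\cong(Y\ot H)^{\dim U}$ maps onto $Y$ by means of
the counit.

(ii) Let $H'$ be the dual space of $H$ with the action
$(h\xi)(x)=\xi(S^{-1}(h)x)$. The evaluation $H\ot H'\to k$ and the coevaluation
$k\to H'\ot H$ are $H$-linear. They make $?\ot H'$ left adjoint to $?\ot H$ on
$\cA$. So there is a nonzero morphism $V\ot H'\to Y$. As $H'$ is a quotient of
some $H^r$, the object $V\ot H'$ is a quotient of $(V\ot H)^r$.
\end{proof}

\section{The extendibility property}

Fix $U$. We repeatedly tensor with $H$ and factor out a trivial submodule. Put
$U_0=U$. Given $U_{j-1}$, choose by Lemma~1.1 a trivial submodule
$T_j\subset U_{j-1}\ot H$ of dimension $\dim U_{j-1}$, and let
\[
p_j:U_{j-1}\ot H\longrightarrow U_j=(U_{j-1}\ot H)/T_j
\]
be the canonical map. Then $\dim U_j=(n-1)^j\dim U$. Define $H$-linear
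surjections
\[
\pi_j:U\ot H^{\ot j}\to U_j,\qquad
\pi_0=\id,\quad\pi_j=p_j\circ(\pi_{j-1}\ot\id_H).
\]
Choose $m\ge1$ so large that
\begin{equation}
n^m>(n-1)^m(\dim U)^2.
\end{equation}

\begin{stmt}{Lemma 2.1}
There is a nonzero $H$-submodule $E\subset H^{\ot m}$ such that
$\pi_m(U\ot E)=0$.
\end{stmt}

\begin{proof}
Let $E$ be the kernel of the linear map $H^{\ot m}\to\Hom_k(U,U_m)$ which sends
$w$ to the map $u\mapsto\pi_m(u\ot w)$. By (2.1) the source has larger dimension
than the target, so $E\ne0$. The identity
\[
u\ot hw=\sum h_{(2)}\bigl(S^{-1}(h_{(1)})u\ot w\bigr)
\]
and the $H$-linearity of $\pi_m$ show that $E$ is a submodule.
\end{proof}

Now let $V$ be any $A$-module. For a submodule $N\subset V\ot U$ put $N_0=N$ and
\begin{align*}
N_j&=(\id_V\ot p_j)(N_{j-1}\ot H)\subset V\ot U_j,\\
\kappa_j(N)&=(N_{j-1}\ot H)\cap(V\ot T_j).
\end{align*}
Both constructions preserve inclusions. Since $T_j$ is trivial, $\kappa_j(N)$ is
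a submodule of $V\ot T_j\cong V^{\dim T_j}$. There are exact sequences
\[
0\to\kappa_j(N)\to N_{j-1}\ot H\to N_j\to0.
\]
Given two submodules $N\subset N'$ of $V\ot U$, put
\[
Y=N'/N,\qquad Y_j=N'_j/N_j,\qquad K_j=\kappa_j(N')/\kappa_j(N).
\]
Then $Y_0=Y$, and the snake lemma yields exact sequences
\begin{equation}
0\to K_j\to Y_{j-1}\ot H\to Y_j\to0.
\end{equation}

\begin{stmt}{Lemma 2.2}
Suppose that $Y\notin\cS$. Then $K_j\notin\cS$ for some $j$ with $1\le j\le m$.
For the least such $j$ the object $K_j$ embeds in $(Y\ot H)^{n^{j-1}}$ in the
category $\cA$.
\end{stmt}

\begin{proof}
Composing the surjections in (2.2), tensored with suitable powers of $H$, we get
surjections $q_j:Y\ot H^{\ot j}\to Y_j$. The map $q_j$ is induced by
$\id_V\ot\pi_j$. If $K_1,\ldots,K_j$ all lie in $\cS$, then $q_j$ is an
isomorphism in $\cA$, by induction on $j$.

The map $\id_V\ot\pi_m$ vanishes on $N'\ot E\subset V\ot U\ot E$. Hence $q_m$
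vanishes on the subobject $Y\ot E$, which is nonzero in $\cA$ by Lemma~1.2(i).
So $q_m$ is not an isomorphism in $\cA$, and the first assertion follows.

For the least $j$ with $K_j\notin\cS$ the map $q_{j-1}$ is an isomorphism in
$\cA$. By (2.2), $K_j$ embeds in
$Y_{j-1}\ot H\cong Y\ot H^{\ot j}\cong(Y\ot H)^{n^{j-1}}$.
\end{proof}

\begin{stmt}{Theorem 2.3}
Let $V$ be an $A$-module.
\begin{itemize}
\item[\rm(i)] For some integer $d$ there is an inclusion-preserving map $\kappa$
from the submodules of $V\ot U$ to the submodules of $V^d$ such that
$\kappa(N')/\kappa(N)\notin\cS$ whenever $N\subset N'$ and $N'/N\notin\cS$. In
particular, if $V$ is Noetherian, Artinian, or of finite length in $\cA$, then so
is $V\ot U$.
\item[\rm(ii)] If $Y$ is a nonzero subquotient of $V\ot U$ in $\cA$, then some
nonzero subquotient of $V$ embeds in $Y\ot H$. In particular, if $V$ is simple in
$\cA$, then $V$ embeds in $Y\ot H$.
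\end{itemize}
\end{stmt}

\begin{proof}
(i) Take $d=\sum_{j=1}^m\dim T_j$ and $\kappa(N)=\bigoplus_{j=1}^m\kappa_j(N)$,
and apply Lemma~2.2.

(ii) By Lemma~2.2 some nonzero subquotient $K$ of a finite direct sum $V^r$
embeds in a finite direct sum of copies of $Y\ot H$. The chain
$0\subset V\subset V^2\subset\dots\subset V^r$ induces a filtration on $K$. Its
first nonzero term $K'$ is a subquotient of $V$. One of the projections
$K'\to Y\ot H$ is nonzero, and its image is the required object.
\end{proof}

\section{Orbits of simple objects}

Let $V$ be a simple object of $\cA$. By Theorem~2.3 the object $V\ot H$ has
finite length. The set $\cO(V)$ of isomorphism classes of its composition factors
will be called the \emph{orbit} of $V$. It contains $V$, since $k$ is a quotient
of $H$. We write $[X:W]$ for the multiplicity of a simple object $W$ in an object
$X$ of finite length.

\begin{stmt}{Proposition 3.1}
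If $W\in\cO(V)$, then $\cO(W)=\cO(V)$, and $W$ is isomorphic both to a subobject
and to a quotient of $V\ot H$.
\end{stmt}

\begin{proof}
The object $W\ot H$ is a subquotient of $V\ot H\ot H\cong(V\ot H)^n$, so
$\cO(W)\subset\cO(V)$. By Theorem~2.3(ii), $V$ embeds in $W\ot H$. Hence
$V\in\cO(W)$, and the two orbits coincide. Exchanging $V$ and $W$, we see that
$W$ embeds in $V\ot H$. Finally, the embedding $V\to W\ot H$ gives by
Lemma~1.2(ii) a nonzero morphism $V\ot H\to W$. It is an epimorphism because $W$
is simple.
\end{proof}

\begin{stmt}{Proposition 3.2}
Let $\cO$ be an orbit. Then
\[
\sum_{W\in\cO}[W\ot H:W]=n.
\]
In particular, $\cO$ has at most $n$ elements. Moreover, there is $W_0\in\cO$
such that $W_0\ot H$ has length at most $n$.
\end{stmt}

\begin{proof}
Consider the square matrix $a$ with entries $a_{WW'}=[W\ot H:W']$, where
$W,W'\in\cO$. All entries are positive by Proposition~3.1. Since $?\ot H$ is
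exact and $W\ot H\ot H\cong(W\ot H)^n$, we have $a^2=na$. So $a/n$ is an
idempotent matrix with positive entries, and its spectral radius is $1$. By
Perron's theorem the eigenvalue $1$ is simple. Thus $a$ has rank $1$ and trace
$n$.

The rows of $a$ are positive multiples of one another. Let $W_0$ label the
smallest row. Then $a_{W_0W}\le a_{WW}$ for all $W$, and so
$\sum_Wa_{W_0W}\le n$.
\end{proof}

\section{Prime ideals of comodule algebras}

A comodule algebra $A\ne0$ is \emph{$H$-prime} if the product of any two nonzero
costable ideals is nonzero. A costable ideal $\fa$ is \emph{$H$-prime} if so is
$A/\fa$. The core of a prime ideal is $H$-prime. Up to and including Theorem~4.5
we assume that $A$ is $H$-prime.

An $A$-bimodule $Y$ can be twisted on either side. If $U$ is a left and $U'$ a
right $H$-module, both finite-dimensional, let $Y\ot U$ and $Y\boxtimes U'$ be
the tensor products over $k$ with the bimodule structures
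\begin{align*}
a(y\ot u)b&=\sum a_{(0)}yb\ot a_{(1)}u&&\text{on }Y\ot U,\\
a(y\ot u')b&=\sum ayb_{(0)}\ot u'b_{(1)}&&\text{on }Y\boxtimes U'.
\end{align*}
Both are instances of (1.1) for the algebra $A\ot A^{\rm op}$. In the first case
$H$ coacts on the factor $A$. In the second case $H^{\rm op}$ coacts on the
factor $A^{\rm op}$.

Call $Y$ \emph{torsion} if $YJ=0$ for some nonzero costable ideal $J$. Since $A$
is $H$-prime, the torsion bimodules form a Serre subcategory $\cT$. If $YJ=0$
with $J$ costable, then $J$ kills $Y\ot U$ and $Y\boxtimes U'$ on the right. So
$\cT$ is stable under both operations. The results of sections~2 and~3 therefore
apply to each of them in the quotient category
\[
\cB=(A\text{-bimodules})/\cT.
\]
Orbits will always refer to the first operation.

We say that an ideal $I$ \emph{almost annihilates} $Y$ if $IY$ is torsion, that
is, if $IYJ=0$ for some nonzero costable ideal $J$.

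\begin{stmt}{Lemma 4.1}
Whether $I$ almost annihilates $Y$ depends only on the isomorphism class of $Y$
in $\cB$. This property passes to subquotients and finite direct sums in $\cB$.
If $I'$ almost annihilates a subobject $Y'$ of $Y$ and $I''$ almost annihilates
$Y/Y'$, then $I'I''$ almost annihilates $Y$.
\end{stmt}

\begin{proof}
Let $f:Y\to Y_1$ be a bimodule map whose kernel and cokernel are killed on the
right by nonzero costable ideals $J_1$ and $J_2$, respectively. If $IYJ=0$, then
$IY_1J_2J=0$. If $IY_1J=0$, then $IYJJ_1=0$. This proves the first assertion,
and the second follows. If $I'Y'J'=0$ and $I''YJ''\subset Y'$, then
$I'I''YJ''J'=0$.
\end{proof}

The union of a chain of ideals with zero core has zero core, because an element
of $A\ot H$ involves only finitely many elements of $A$. By Zorn's lemma we can
choose an ideal $P_0$ maximal among the ideals with zero core. Put
\[
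B=A/P_0,\qquad Z=B\ot H.
\]

\begin{stmt}{Lemma 4.2}
The bimodules $B$ and $Z$ have no nonzero torsion subbimodules, and both are
nonzero. The bimodule $B$ is simple in $\cB$. The left annihilator of $Z$ is
zero.
\end{stmt}

\begin{proof}
We have $P_0\ne A$ since $A_H=A\ne0$. Let $J$ be a nonzero costable ideal, and
put $I=\{a\in A\mid aJ\subset P_0\}$. This is an ideal containing $P_0$. If
$I\ne P_0$, then $I_H\ne0$, and $I_HJ$ is a nonzero costable ideal inside $P_0$,
which is impossible. So $J$ kills no nonzero element of $B$ on the right. The
same holds for $Z$, which is $B^n$ as a right module.

Every proper quotient of $B$ has the form $A/I$ with $I_H\ne0$ and is therefore
torsion. Thus $B$ is simple in $\cB$. The last assertion is Lemma~1.1(iii).
\end{proof}

Put $\cO=\cO(B)$. By Proposition~3.1 each $W\in\cO$ is represented by a
subbimodule $Z_W\subset Z$. Let $P_W$ be the left annihilator of $Z_W$. If $IZ_W$
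is torsion, then it is zero by Lemma~4.2. So for every ideal $I$
\begin{equation}
I\text{ almost annihilates }W\quad\Longleftrightarrow\quad I\subset P_W.
\end{equation}

\begin{stmt}{Lemma 4.3}
Each $P_W$ is a prime ideal with zero core. Some product of at most $n$ ideals of
the form $P_W$, with repetitions allowed, is zero.
\end{stmt}

\begin{proof}
The ideal $P_W$ is proper since $Z_W\ne0$. Suppose that $I'I\subset P_W$ and
$I\not\subset P_W$. Then $IZ_W$ is a subbimodule of $Z_W$ which is not torsion.
As $W$ is simple, $IZ_W$ also represents $W$. It is killed by $I'$, so
$I'\subset P_W$ by (4.1). Thus $P_W$ is prime.

The core $J$ of $P_W$ kills $Z_W\ot H$ on the left by Lemma~1.1(iii). Since $B$
embeds in $W\ot H$ in $\cB$, the ideal $J$ almost annihilates $B$. Hence $JB=0$.
So $J\subset P_0$, and therefore $J=0$.

Choose $W_0$ as in Proposition~3.2. Let $W_1,\ldots,W_\ell$, where $\ell\le n$,
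be the factors of a composition series of $W_0\ot H$, listed from the bottom. By
Lemma~4.1 the ideal $I=P_{W_1}\cdots P_{W_\ell}$ almost annihilates $W_0\ot H$.
Now $B$ embeds in $W_0\ot H$, whence $Z$ embeds in
$W_0\ot H\ot H\cong(W_0\ot H)^n$. So $IZ$ is torsion. By Lemma~4.2 we get $IZ=0$
and then $I=0$.
\end{proof}

It remains to exclude inclusions between the ideals $P_W$. For this we use the
extendibility property on the other side.

\begin{stmt}{Lemma 4.4}
Each $P_W$ is maximal among the ideals with zero core.
\end{stmt}

\begin{proof}
Put $P=P_W$. By Proposition~3.1 there is a subbimodule $N\subset Z$ with
$Z/N\cong W$ in $\cB$. Put $Y=Z/(N+PZ)$. Since $P$ almost annihilates $Z/N$, we
still have $Y\cong W$ in $\cB$. The left annihilator of $Y$ contains $P$, and so
it equals $P$ by (4.1).

Let $h_1,\ldots,h_n$ be a basis of $H$ and $h_1^*,\ldots,h_n^*$ the dual basis.
View $H^*$ as a right $H$-module by the rule $(\xi h)(x)=\xi(hx)$. Denote by
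$y_i$ the image of $1\ot h_i\in Z$ in $Y$. These elements generate $Y$ as a right
$A$-module. In $Z$ we have $a(1\ot h_i)=\sum(1\ot a_{(1)}h_i)a_{(0)}$ for
$a\in A$. Hence
\[
ay_i=\sum_j\sum h_j^*(a_{(1)}h_i)\,y_ja_{(0)}.
\]
It follows that the element $y=\sum_iy_i\ot h_i^*$ of $Y\boxtimes H^*$ satisfies
\[
ay=\sum_j\sum y_ja_{(0)}\ot h_j^*a_{(1)}=ya.
\]
So $a\mapsto ay$ is a bimodule map $A\to Y\boxtimes H^*$. Its kernel consists of
the elements which kill all $y_i$ on the left, and these form the left
annihilator of $Y$. Thus $A/P$ embeds in $Y\boxtimes H^*$ as a bimodule.

Let $I\supset P$ be an ideal with zero core. Then $A/I$ is a subquotient of
$Y\boxtimes H^*$, and $A/I$ is not torsion. Apply Theorem~2.3(ii) to the Hopf
algebra $H^{\rm op}$ and the simple object $Y$ of $\cB$. It shows that $Y$ embeds
in $(A/I)\boxtimes H$ in $\cB$. The latter bimodule is killed by $I$ on the left.
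So $I$ almost annihilates $W$, and $I\subset P$ by (4.1).
\end{proof}

\begin{stmt}{Theorem 4.5}
Let $A$ be an $H$-prime comodule algebra. The following conditions on an ideal
$P$ of $A$ are equivalent:
\begin{itemize}
\item[\rm(a)] $P$ is a minimal prime of $A$,
\item[\rm(b)] $P$ is prime and $P_H=0$,
\item[\rm(c)] $P$ is maximal among the ideals with zero core.
\end{itemize}
There are at least one and at most $n$ such ideals, and the $n$th power of their
intersection is zero.
\end{stmt}

\begin{proof}
By Lemma~4.3 every prime contains some $P_W$. By Lemma~4.4 there are no proper
inclusions between the $P_W$. So these ideals are precisely the minimal primes,
and they satisfy (b) and (c).

If $P$ satisfies (b), then it contains some $P_W$, and $P=P_W$ by Lemma~4.4.
Suppose that $P$ satisfies (c), and let $I,I'$ be ideals properly containing $P$.
Then $II'$ contains the nonzero costable ideal $I_HI'_H$, so
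$II'\not\subset P$. Thus (c) implies (b).

The final assertions follow from Proposition~3.2 and Lemma~4.3.
\end{proof}

For an $H$-prime ideal $\fa$ of an arbitrary comodule algebra, Theorem~4.5 can be
applied to $A/\fa$. It describes the primes with core $\fa$.

\begin{stmt}{Proposition 4.6}
Let $A$ be any right $H$-comodule algebra, $P$ a prime of $A$, and $\fb$ an
$H$-prime ideal containing $P_H$. Then some prime $P_1\supset P$ has core $\fb$.
\end{stmt}

\begin{proof}
Passing to $A/P_H$, we may assume that $P_H=0$. Then $\rho$ induces an embedding
of left $A$-modules $A\to(A/P)\ot H$. Construct $B$, $Z$ and $\cO$ as above for
the $H$-prime algebra $A/\fb$.

As a left $A$-module $B$ is a nonzero quotient of $A$, and so it is a subquotient
of $(A/P)\ot H$. By Theorem~2.3(ii) with $\cS=0$, some nonzero subquotient of
$A/P$ embeds in the left $A$-module $B\ot H=Z$. Therefore the subbimodule
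\[
Z'=\{z\in Z\mid Pz=0\}
\]
is nonzero. By Lemma~4.2 it is not torsion over $A/\fb$, so it has a composition
factor $W\in\cO$. The image of $P$ in $A/\fb$ almost annihilates $W$, and by
(4.1) this image lies in $P_W$. Take $P_1$ to be the preimage of $P_W$ in $A$.
\end{proof}

\begin{stmt}{Corollary 4.7}
Let $A$ be a right $H$-comodule algebra with prime radical $N$.
\begin{itemize}
\item[\rm(i)] If $A$ is prime, then each nonzero ideal of $A$ contains a nonzero
costable ideal.
\item[\rm(ii)] $N^n\subset N_H$. If $A$ has no nonzero nilpotent costable ideals,
then $N^n=0$.
\end{itemize}
\end{stmt}

\begin{proof}
Assertion (i) is the implication (b)$\Rightarrow$(c) of Theorem~4.5 for $P=0$.
The same theorem gives $N^n\subset\fa$ for each $H$-prime ideal $\fa$. Hence
$N^n\subset\bigcap_PP_H=N_H$, where $P$ runs over all primes.

Suppose that $A$ has no nonzero nilpotent costable ideals, but $N_H\ne0$. Choose
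nonzero finite-dimensional subcomodules $C_0\subset N_H$ and
$C_{i+1}\subset(AC_iA)^2$ for $i\ge0$. Let $\fa$ be maximal among the costable
ideals containing no $C_i$. Any larger costable ideal contains $C_i$ for all large
$i$, so $\fa$ is $H$-prime. By Theorem~4.5 it is the core of a prime. Then
$C_0\subset N_H\subset\fa$, a contradiction.
\end{proof}

\section{Modules over Galois extensions}

From now on $R\subset A$ is a faithfully flat $H$-Galois extension. This means
that $R=A^{{\rm co}\,H}$, that $A$ is faithfully flat over $R$, and that the map
\[
A\ot_RA\to A\ot H,\qquad a\ot b\mapsto\sum a_{(0)}b\ot a_{(1)},
\]
is bijective. As $S$ is bijective, this is equivalent to the usual Galois
condition. Tensoring with an $A$-module $V$, we obtain
\begin{equation}
A\ot_RV\cong V\ot H\quad\text{in }\AM.
\end{equation}

By Schneider's theorem \cite[Th.~I]{Sch}, faithful flatness holds on both sides,
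and $M\mapsto A\ot_RM$ is an equivalence from $R$-modules to $\AMH$. Its inverse
takes coinvariants. The same is true for right modules.

The following two lemmas are known; compare \cite{MS}. We include the arguments
in order to fix the correspondences.

\begin{stmt}{Lemma 5.1}
The maps $I\mapsto I\cap R$ and $\fa\mapsto A\fa$ are mutually inverse bijections
between the costable ideals of $A$ and the $H$-stable ideals of $R$. They
preserve inclusions and products. For any ideal $I$ of $A$ we have
$I\cap R=I_H\cap R$.
\end{stmt}

\begin{proof}
A costable ideal $I$ is a Hopf module on each side with coinvariants $I\cap R$.
Hence $I=A(I\cap R)=(I\cap R)A$. If $\fa$ is $H$-stable, then
$A\fa\cong A\ot_R\fa$ is a costable ideal with coinvariants $\fa$. Also
$(A\fa)(A\fb)=A\fa\fb$ for $H$-stable $\fa$ and $\fb$. The last assertion holds
since $\rho(r)=r\ot1$ for $r\in R$.
\end{proof}

The algebra $A$ is a left $H^*$-module algebra whose $H^*$-stable ideals are the
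costable ones. Put $A'=A\#H^*$. Then $A\subset A'$ is a faithfully flat
$H^*$-Galois extension, and the $A'$-modules are the objects of $\AMH$. So
$M\mapsto A\ot_RM$ is a Morita equivalence from $R$-modules to $A'$-modules.

This equivalence induces a bijection $\fc\mapsto\fc'$ between the ideals of $R$
and those of $A'$. It is determined by the condition that $\fc$ kills $M$ if and
only if $\fc'$ kills $A\ot_RM$. It preserves inclusions and products, and hence
also primeness.

\begin{stmt}{Lemma 5.2}
Under this bijection the $H$-stable ideals of $R$ correspond to the costable
ideals of the $H^*$-comodule algebra $A'$. In particular, $(\fc:H)'$ is the core
of $\fc'$.
\end{stmt}

\begin{proof}
By Lemma~5.1 for the extension $A\subset A'$, the costable ideals of $A'$ are the
ideals $I\#H^*$ with $I$ a costable ideal of $A$. Write $I=A\fa=\fa A$, where
$\fa=I\cap R$. The ideal $I\#H^*$ kills $A\ot_RM$ if and only if $I$ does. Since
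$M$ embeds in $A\ot_RM$, this happens if and only if $\fa M=0$. So
$\fa'=I\#H^*$.
\end{proof}

\begin{stmt}{Theorem 5.3}
Let $V$ be an $A$-module and $M$ an $R$-module.
\begin{itemize}
\item[\rm(i)] $V$ is Noetherian, is Artinian, or has Krull dimension $\alpha$
over $A$ if and only if it has the same property over $R$. The same holds for
the $R$-module $M$ and the $A$-module $A\ot_RM$.
\item[\rm(ii)] $\len_RV\le n\cdot\len_AV$ and
$\len_A(A\ot_RM)\le n\cdot\len_RM$.
\item[\rm(iii)] $J(R)^n\subset J(A)$ and $J(A)^n\subset J(R)A$.
\end{itemize}
\end{stmt}

\begin{proof}
The $R$-submodules of $M$ correspond to the $A'$-submodules of $A\ot_RM$. So the
assertions about $M$ in (i) and (ii) are the assertions about $V$ for the
extension $A\subset A'$. We prove the latter, using sections~2 and~3 with
$\cS=0$.

(i) Write $L$ for the lattice of submodules over the indicated ring. Faithful
flatness, (5.1) and Theorem~2.3(i) give strictly increasing maps
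\[
L_A(V)\subset L_R(V)\longrightarrow L_A(V\ot H)\longrightarrow L_A(V^d).
\]
The $A$-modules $V$ and $V^d$ satisfy the same chain conditions and have the same
Krull dimension. A strictly increasing map cannot lower the deviation of a poset
\cite[Ch.~6]{MR}. This proves (i).

(ii) We may assume that $V$ is simple. By (i) it has a composition series over
$R$, say with factors $M_1,\ldots,M_\ell$. By (5.1) the module $V\ot H$ has a
filtration with nonzero factors $X_i=A\ot_RM_i$. By Theorem~2.3(ii), $V$ embeds in
$X_i\ot H$. But $X_i\in\AMH$, so $X_i\ot H\cong X_i^{\,n}$ by Lemma~1.1(ii).
Thus $V$ is a composition factor of every $X_i$. Proposition~3.2 yields
\[
\ell\le[V\ot H:V]\le n.
\]

(iii) By (ii), $J(R)^n$ kills every simple $A$-module. Also by (ii), $J(A)^n$ is
contained in the ideal $I=\bigcap_M\ann_A(A\ot_RM)$, where $M$ runs over the
simple $R$-modules. The annihilator of any $X\in\AMH$ is costable, since by
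Lemma~1.1 it coincides with the annihilator of $X\ot H$. So $I$ is costable.
Since $I\cap R\subset J(R)$, we get $I=(I\cap R)A\subset J(R)A$.
\end{proof}

\begin{stmt}{Corollary 5.4}
Let $R$ be a left $H$-module algebra. If $R$ satisfies the ascending
(respectively, descending) chain condition on $H$-stable left ideals, then $R$ is
left Noetherian (respectively, left Artinian). If $0$ and $R$ are the only
$H$-stable left ideals, then $R$ has length at most $n$ as a left $R$-module.
\end{stmt}

\begin{proof}
Apply Theorem~5.3 with $A=R\#H$ and $V=R$.
\end{proof}

Bergen, Cohen and Fischman \cite{BCF} studied algebras $R$ that are simple
$R\#H$-modules under the additional assumption of finite left Goldie rank.
Corollary~5.4 shows that this assumption always holds.

\section{The Krull relations}

\begin{stmt}{Theorem 6.1}
Let $R\subset A$ be a faithfully flat $H$-Galois extension, $n=\dim H$.
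\begin{itemize}
\item[\rm(i)] Over each prime $Q$ of $R$ lie at least one and at most $n$ primes
of $A$. The $n$th power of their intersection is contained in $(Q:H)A$.
\item[\rm(ii)] Each prime $P$ of $A$ lies over at least one and at most $n$
primes of $R$. The $n$th power of their intersection is contained in $P\cap R$.
\item[\rm(iii)] If an ideal $I$ of $A$ properly contains a prime $P$, then
$I\cap R\ne P\cap R$.
\item[\rm(iv)] If an ideal $\fc$ of $R$ properly contains a prime $Q$, then
$(\fc:H)\ne(Q:H)$.
\item[\rm(v)] If $P$ lies over $Q$, and $Q_1\supset Q$ is a prime of $R$, then
some prime $P_1\supset P$ of $A$ lies over $Q_1$.
\item[\rm(vi)] If $P$ lies over $Q$, and $P_1\supset P$ is a prime of $A$, then
$P_1$ lies over some prime $Q_1\supset Q$ of $R$.
\end{itemize}
\end{stmt}

\begin{proof}
Lemmas 5.1 and 5.2 identify three sets: the $H$-stable ideals of $R$, the
costable ideals of $A$, and the costable ideals of $A'$. An $H$-stable ideal
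$\fa$ corresponds to $\fa A$ and to $\fa'$. These identifications preserve
inclusions and products. So $\fa A$ is $H$-prime if and only if $\fa'$ is
$H^*$-prime. Furthermore,
\[
P\cap R=\fa\ \Longleftrightarrow\ P_H=\fa A,\qquad\qquad
(Q:H)=\fa\ \Longleftrightarrow\ (Q')_{H^*}=\fa'.
\]
In particular, $\fa A$ and $\fa'$ are $H$-prime and $H^*$-prime, respectively,
whenever $\fa$ is either $P\cap R$ for a prime $P$ of $A$ or $(Q:H)$ for a prime
$Q$ of $R$.

For (i), apply Theorem~4.5 to $A/\fa A$ with $\fa=(Q:H)$. For (iii), apply the
implication (b)$\Rightarrow$(c) of that theorem to $A/P_H$. For (v), apply
Proposition~4.6 with $\fb=(Q_1:H)A$.

The other three assertions follow from the same results for the $H^*$-comodule
algebra $A'$, transferred to $R$ by the bijection $\fc\mapsto\fc'$. For (ii) use
$A'/(P\cap R)'$, and for (iv) use $A'/(Q:H)'$. For (vi) use the prime $Q'$ and
the $H^*$-prime ideal $(P_1\cap R)'$.
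\end{proof}

In the terminology of \cite{MS}, assertions (i) and (ii) are $n$-lying over and
its dual. Assertions (iii) and (iv) give incomparability and its dual, while (v)
and (vi) are going up and its dual.

\begin{stmt}{Corollary 6.2}
Suppose that $P$ lies over $Q$, and put $\fa=P\cap R$. Then $P$ is a minimal
prime over $\fa A$, and $Q$ is a minimal prime over $\fa$. Moreover, $P$ is left
primitive if and only if so is $Q$.
\end{stmt}

\begin{proof}
Minimality is part of Theorem~4.5 for $A/\fa A$ and for $A'/\fa'$.

Let $P$ be the annihilator of a simple $A$-module $V$. By Theorem~5.3, $V$ has
finite length over $R$, and its annihilator in $R$ is $\fa$. A product of
annihilators of its composition factors lies in $\fa$, and hence in $Q$. So one of
these annihilators lies between $\fa$ and $Q$. It is a primitive ideal, and it
equals $Q$ by minimality.

Conversely, let $Q$ be the annihilator of a simple $R$-module $M$. The $A$-module
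$A\ot_RM$ has finite length. Its annihilator $I$ is costable, contains $\fa A$,
and satisfies $I\cap R\subset Q$. Hence $I=\fa A$. The preceding argument now
shows that $P$ is the annihilator of a composition factor of $A\ot_RM$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BL} Yu.~A. Bahturin and V. Linchenko, \emph{Identities of algebras with
actions of Hopf algebras}, J. Algebra \textbf{202} (1998) 634--654.

\bibitem{BCF} J. Bergen, M. Cohen and D. Fischman, \emph{Irreducible actions and
faithful actions of Hopf algebras}, Israel J. Math. \textbf{72} (1990) 5--18.

\bibitem{Ch87} W. Chin, \emph{Prime ideals in restricted differential operator
rings}, Israel J. Math. \textbf{60} (1987) 236--256.

\bibitem{Ch90} W. Chin, \emph{Spectra of smash products}, Israel J. Math.
\textbf{72} (1990) 84--98.

\bibitem{CM} M. Cohen and S. Montgomery, \emph{Group-graded rings, smash
products, and group actions}, Trans. Amer. Math. Soc. \textbf{282} (1984)
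237--258.

\bibitem{CST} K. Coulembier, M. Stroi\'nski and D. Tubbenhauer, \emph{Simple
algebras and exact module categories}, arXiv:2501.06629.

\bibitem{EO} P. Etingof and V. Ostrik, \emph{Finite tensor categories}, Mosc.
Math. J. \textbf{4} (2004) 627--654.

\bibitem{Ga} P. Gabriel, \emph{Des cat\'egories ab\'eliennes}, Bull. Soc. Math.
France \textbf{90} (1962) 323--448.

\bibitem{LP} M. Lorenz and D.~S. Passman, \emph{Prime ideals in crossed products
of finite groups}, Israel J. Math. \textbf{33} (1979) 89--132.

\bibitem{MR} J.~C. McConnell and J.~C. Robson, \emph{Noncommutative Noetherian
Rings}, Wiley, 1987.

\bibitem{Mo} S. Montgomery, \emph{Hopf Algebras and Their Actions on Rings},
Amer. Math. Soc., 1993.

\bibitem{MS} S. Montgomery and H.-J. Schneider, \emph{Prime ideals in Hopf Galois
extensions}, Israel J. Math. \textbf{112} (1999) 187--235.

\bibitem{Sch} H.-J. Schneider, \emph{Principal homogeneous spaces for arbitrary
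Hopf algebras}, Israel J. Math. \textbf{72} (1990) 167--195.

\bibitem{Sk10} S. Skryabin, \emph{Hopf algebra orbits on the prime spectrum of a
module algebra}, Algebr. Represent. Theory \textbf{13} (2010) 1--31.

\bibitem{Sk11} S. Skryabin, \emph{Structure of $H$-semiprime Artinian algebras},
Algebr. Represent. Theory \textbf{14} (2011) 803--822.

\bibitem{Sk25} S. Skryabin, \emph{On Takeuchi's correspondence},
arXiv:2501.06045.

\bibitem{SvO} S. Skryabin and F. Van Oystaeyen, \emph{The Goldie theorem for
$H$-module algebras}, J. Algebra \textbf{305} (2006) 292--320.

\end{thebibliography}
\end{document}
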